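\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\tPhi}{\widetilde\Phi}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Dynamical Mordell-Lang on projective space]{The dynamical Mordell-Lang conjecture for endomorphisms of projective space in positive characteristic}
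\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an algebraically closed field of odd characteristic $p$, let $N\ge2$, and let $\Phi$ be an endomorphism of $\bP^N_K$ of degree $d\ge3$. We show that if $\Phi$ lies in a certain dense Zariski open subset of the space of such maps, then every orbit of $\Phi$ meets every proper subvariety in a finite set. Thus the dynamical Mordell-Lang conjecture in characteristic $p$ holds for a general endomorphism of $\bP^N$, with no restriction on the point, on the subvariety, or on the field of definition. We derive this from a criterion for Zariski dense orbits, whose main hypotheses are that $\Phi$ has a free simple branch divisor and preserves no web.
\end{abstract}

\maketitle

\section{Introduction}

We write $\N_0$ for the set of nonnegative integers and $p$ for a prime number. Subvarieties are closed, and an arithmetic progression may consist of a single element. The orbit of a point $\alpha$ under a self-map $\Phi$ is $\cO_\Phi(\alpha)=\{\Phi^n(\alpha)\colon n\in\N_0\}$. An irreducible subvariety $Z$ is \emph{periodic} of period $t\ge1$ if $\Phi^t(Z)=Z$. We denote by $\End_d^N$ the variety over $\F_p$ of endomorphisms of $\bP^N$ given by forms of degree $d$.

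Let $\Phi$ be an endomorphism of a quasiprojective variety over a field $K$, let $\alpha$ be a $K$-point, and let $V$ be a subvariety. In characteristic $0$, the dynamical Mordell-Lang conjecture asserts that
$$S=\{n\in\N_0\colon \Phi^n(\alpha)\in V\}$$
is a finite union of arithmetic progressions (see \cite{book}). In characteristic $p$ the Frobenius produces other sets, and Ghioca and Scanlon proposed the following substitute \cite[Conjecture~13.2.0.1]{book}.

\begin{conjecture}\label{conj}
If $K$ has characteristic $p$, then $S$ is a finite union of arithmetic progressions and of sets $\{\sum_{j=1}^m c_jp^{k_jn_j}\colon n_j\in\N_0\}$, where $c_j\in\Q$ and $k_j\in\N_0$.
\end{conjecture}

\begin{example}\label{additive}
Let $p$ be odd, let $\Phi$ be the endomorphism $(x,y)\mapsto(x^p+x,\,y^p-y)$ of $\bP^2$ over $\F_p(t)$, let $\alpha=(t,t)$, and let $V$ be the line $x-y=2t$. Then $n\in S$ if and only if $(z+1)^n-(z-1)^n=2$ in $\F_p[z]$. So $S$ is the set of powers of $p$. More examples of this kind appear in \cite{XY2}.
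\end{example}

The main result known for all maps is the following.

\begin{theorem}[Bell-Ghioca-Tucker {\cite[Theorem~1.4]{BGT}}]\label{weak}
The set $S$ is the union of finitely many arithmetic progressions and a set of Banach density $0$.
\end{theorem}

Most of the precise results concern algebraic groups. Derksen \cite{Der} treated linear recurrences. Ghioca \cite{Ghi} proved Conjecture~\ref{conj} for curves in tori, and Corvaja, Ghioca, Scanlon and Zannier \cite{CGSZ} studied semiabelian varieties. Xie and Yang \cite{XY1} described $S$ for maps of bounded degree, and found that the list of sets in Conjecture~\ref{conj} must in general be enlarged. Away from groups, height comparisons settle certain cases of curves and of split maps \cite{Xie,XY2}, and Yang \cite{Yan} treated totally inseparable liftings of the Frobenius on $\bP^N$. The height comparisons require two different growth rates, which an endomorphism of $\bP^N$ does not have.

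It is widely expected that sets as in Example~\ref{additive} always come from algebraic groups. Gao and Yang \cite[Conjecture~1.2]{GY} recently stated a conjecture in this spirit and proved it for semiabelian varieties. For an endomorphism of $\bP^N$ whose degree is not a power of $p$, it predicts that a Zariski dense orbit meets each proper subvariety finitely often. We prove this prediction, and Conjecture~\ref{conj}, for a general endomorphism.

\begin{theorem}\label{general}
Let $p$ be odd, let $N\ge2$ and let $d\ge3$. There is a dense Zariski open subset $\mathcal U\subset\End_d^N$ with the following property. For each algebraically closed field $K$ of characteristic $p$, each $\Phi\in\mathcal U(K)$, each $\alpha\in\bP^N(K)$ and each subvariety $V\subsetneq\bP^N_K$, the set $\cO_\Phi(\alpha)\cap V$ is finite. In particular, $S$ is a finite union of arithmetic progressions.
\end{theorem}

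In characteristic $0$, Fakhruddin \cite{Fak} obtained this conclusion for maps with algebraically independent coefficients. Theorem~\ref{general} requires no transcendence: $\mathcal U$ has points over every large finite field of characteristic $p$. It follows from a criterion which applies to individual maps.

\begin{definition}
Let $\Phi$ be a separable endomorphism of $X=\bP^N$ of degree $d$, and let $R$ be the divisor of $\det d\Phi$.
\begin{itemize}
\item[(a)] A prime divisor $B$ is a \emph{free simple branch divisor} if the fiber over a general point of $B$ has exactly $d^N-1$ points, and $B\not\subset\Phi^n(R)$ for all $n\ge2$.
\item[(b)] An \emph{invariant web} of rank $q$, where $0<q<N$, is a nonempty closed subset of the Grassmann bundle $\Gr_q(TX)$ which $d\Phi$ maps into itself over $X\setminus R$, and whose components are dominant and generically finite over $X$. No integrability is required.
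\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Let $K$ be an algebraically closed field of odd characteristic, let $N\ge2$, and let $\Phi$ be a separable endomorphism of $\bP^N_K$ of degree $d\ge3$. Assume that
\begin{itemize}
\item[(A)] $\Phi$ has a free simple branch divisor $B$;
\item[(B)] each periodic subvariety $Z\subset B$, of period $t$, has multiplicity less than $d^t$ in the scheme $\Phi^{-t}(Z)$;
\item[(C)] $\Phi$ has no invariant web.
\end{itemize}
Then each Zariski dense orbit of $\Phi$ meets each proper subvariety in a finite set.
\end{theorem}

The paper is organized as follows. Section~\ref{sec:val} recalls intersection theory in the language of valuations and describes our strategy. In Section~\ref{sec:back} we show that backward orbits are rarely close to loci of codimension $2$. We prove Theorem~\ref{main} in Section~\ref{sec:proof}, and Theorem~\ref{general} in Section~\ref{sec:general}.

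\section{Valuations and intersection numbers}\label{sec:val}

Let $K$ be algebraically closed, and let $E$ be an algebraically closed extension of finite transcendence degree $m\ge1$. A \emph{valuation} is a real valuation $v$ of $E$ which is trivial on $K$; we put $\log|a|=-v(a)$. Limits of bounded sequences are taken along a fixed nonprincipal ultrafilter. The letter $C$ denotes positive rational constants, which may change from line to line.

\begin{definition}
A \emph{nef function} is a function $v\mapsto\max_{a\in A}\log|a|$, where $A\subset E^*$ is finite and nonempty. It is \emph{principal} if $A$ is a singleton. A \emph{model function} is a difference of nef functions. We write $\varphi\sim\psi$ if $\psi-\varphi$ is principal, and $\varphi\preceq\psi$ if $\psi-\varphi$ is bounded below by a principal function. A \emph{positive functional} is a $\Q$-linear real-valued map $\mu$ on model functions such that $\mu(\varphi)\ge0$ whenever $\varphi\succeq0$.
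\end{definition}

Nef functions are $\succeq0$, and they are stable under sums, maxima and positive rational multiples. We put $\varphi^+=\max(\varphi,0)$. A family of nef functions is \emph{bounded} if its members are all $\preceq$ one fixed nef function.

Fix a subfield $E_0$, finitely generated over $K$, whose algebraic closure is $E$. Any finitely many model functions are Cartier divisors on a normal projective model of a finite extension $E'/E_0$. Nef functions give base point free divisors, and nonnegative functions give effective divisors. Dividing intersection numbers by $[E':E_0]$, we obtain a symmetric multilinear product $\varphi_1\cdots\varphi_m$ which is invariant under $\operatorname{Aut}(E/E_0)$. Changing $E_0$ multiplies it by a constant.

\begin{proposition}\label{int}
Let $Y$ denote a product of the appropriate number of nef functions.
\begin{itemize}
\item[(a)] If $\varphi\succeq0$, then $\varphi Y\ge0$.
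\item[(b)] If $\varphi\ge0$ and $\psi$ vanishes wherever $\varphi>0$, then $\varphi\psi Y=0$.
\item[(c)] If $0\le\varphi\le\psi$ and $\psi$ is nef, then $\varphi^2Y\le\psi^2Y$.
\item[(d)] If $\varphi,\psi$ are nef, then $(\varphi^kY)(\psi^kY)^{k-1}\le(\varphi\psi^{k-1}Y)^k$.
\item[(e)] If $\varphi,\psi$ are nef and $\varphi^m>m\varphi^{m-1}\psi$, then $\psi\preceq\varphi$.
\item[(f)] We have $\max_{A}\log|a|\le\max_{A'}\log|a'|$ if and only if each $a\in A$ satisfies an equation $a^k+c_1a^{k-1}+\dots+c_k=0$, where $c_l$ is a form of degree $l$ over $K$ in the elements of $A'$.
\end{itemize}
\end{proposition}

\begin{proof}
Part~(a) is clear, and in (b) the two divisors have disjoint supports. For (c) we may assume by continuity that $\psi$ and the factors of $Y$ are ample. The Hodge index theorem then gives $(\varphi^2Y)(\psi^2Y)\le(\varphi\psi Y)^2\le(\psi^2Y)^2$. Part~(d) is the Khovanskii-Teissier inequality and (e) is Siu's criterion for bigness; the proofs in \cite[\S1.6 and Theorem~2.2.15]{Laz} work in any characteristic. Part~(f) is the valuative criterion for integral dependence.
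\end{proof}

By (f), an inequality between model functions in an ultraproduct of fields holds in almost all factors.

Let $y$ be an $E$-point of a projective $K$-scheme. For a very ample bundle $\cH$, let $h_{\cH}(y)$ be the nef function given by homogeneous coordinates of $y$. It is defined up to $\sim$, and for $\cO(1)$ on projective space we write $h(y)$. For a closed subscheme $Z$ not containing $y$, let $\lambda_Z(y)$ be the function $v\mapsto\min_g v(g(y))$, where $g$ runs over local equations of $Z$ at the center of $y$ under $v$. If $Z$ is cut out by sections of $\cH^{k}$, then $kh_{\cH}(y)-\lambda_Z(y)$ is nef. For a hypersurface $Z$ in projective space, $\lambda_Z(y)\sim\deg(Z)h(y)$.

\begin{lemma}\label{loj}
On a fixed projective $K$-scheme, let $\varphi$ and $\psi\ge0$ be obtained from finitely many $\lambda_Z$ by sums, differences, maxima and minima. Assume that $\psi=0$ implies $\varphi\le0$, for all points and all valuations. Then $\varphi\le C\psi$, where $C$ does not depend on the point.
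\end{lemma}

\begin{proof}
After blowing up and normalizing, $\varphi^+$ and $\psi$ are effective Cartier divisors. By hypothesis, the support of the first lies in that of the second.
\end{proof}

\subsection{Strategy for proving Theorem~\ref{main}}
We work over a function field and differentiate the points of the orbit, as Buium \cite{Bui} did for the Mordell-Lang conjecture; jets are also used in \cite{Yan}. If $\Phi^n(\alpha)\in V$, then the $r$-jet of $\Phi^{n-j}(\alpha)$ lies on a variety determined by $V$, and it has height $O(d^{n-j})$. We show that for a suitable $r$, this height is at least a fixed multiple of the height of $\Phi^n(\alpha)$. This is absurd for large $j$.

The obstruction to such an inequality is an integer $\kappa_r$, and we show that it cannot stabilize at a positive value as $r$ grows. Otherwise we get positive functionals for which all the jets are small. A jet passing through the fold above $B$ becomes tangent to $B$, so its conjugate preimages are tangent to the other components of $\Phi^{-1}(B)$. The equation of $V$ lets us transfer this tangency to the conjugate functional, by an algebraic version of the comparison principle of Bedford and Taylor \cite{BT}. This contradicts the estimates of Section~\ref{sec:back}.

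\section{Backward orbits}\label{sec:back}

In this section and the next, $X=\bP^N_K$ and $\Phi$ is as in Theorem~\ref{main}. Since $p$ is odd, $\Phi^*B=2R_0+R_1$, where $R_0$ is prime and birational to $B$, and $\Phi$ is \'etale at the generic points of $R_1$. By (A), no component of $\Phi^{-1}(B)$ lies in $\Phi^n(R)$ for any $n\ge1$, and the divisors $\Phi^{-t}(B)$, for $t\ge0$, have pairwise no common component.

For a bounded sequence $(a_i)$, let $\Av(a_i)=\lim_n\frac1n\sum_{i\le n}a_i$. This average is shift invariant. The \emph{density} of a set of indices is the average of its indicator function. We ignore sets of indices of density $0$.

\begin{definition}
A sequence $(x_i)_{i\ge0}$ of points of $X$ over an extension of $K$ is \emph{admissible} if $\Phi(x_{i+1})=x_i$, if $x_0\notin X(K)$, if $x_i\notin R$ for $i\ge1$, and if $\{i\colon x_i\in Y\}$ has density $0$ for each subvariety $Y\subsetneq X$.
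\end{definition}

We fix an admissible sequence in $X(E)$ and a positive functional $\mu$. Note that $h(x_i)\sim d^{-i}h(x_0)$. We say that $Z\subsetneq X$ is \emph{negligible} if $\Av\big(d^i\mu(\lambda_Z(x_i))\big)=0$. This depends only on the support of $Z$, and it is preserved by finite unions. The estimates below are averaged dynamical analogues of Yamanoi's theorem \cite{Yam} on abelian varieties; for a related statement at a fixed place, see \cite{Mat}.

\subsection{Subsets of codimension two}

\begin{lemma}\label{siegel}
Let $n\ge2$, let $C\ge1$, and let $\mathcal T\subset\N_0$ have $J$ elements. For $t\in\mathcal T$, let $g_t,g_t'$ be coprime forms on $\bP^n$ of degree at most $Cd^t$. Then there exist $k\ge1$ and a nonzero form $G$ of degree at most $2nCk\sqrt J$ such that
$$\lambda_G\ge k\max_{t\in\mathcal T}d^{-t}\min(\lambda_{g_t},\lambda_{g_t'}).$$
\end{lemma}

\begin{proof}
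Let $k=d^{\max\mathcal T}$. The $(k/d^t)$-th powers of $g_t$ and $g_t'$ generate a complete intersection ideal. Membership in it imposes at most $C^2k^2\binom{M+n-2}{n-2}$ linear conditions on forms of degree $M$. For $M=\lceil nCk\sqrt J\rceil$, the total number of conditions is less than $\binom{M+n}{n}$.
\end{proof}

We will combine this with the fact that a sum of nonnegative numbers is at most their maximum plus the sum of their pairwise minima. Thus, if $\psi_i\ge0$ and $\mu(\psi_i)=O(d^{-i})$, then
\begin{equation}\label{overlap}
J\Av\big(d^i\mu(\psi_i)\big)\le\Av\Big(d^i\mu\big(\max_{t\in\mathcal T}d^{-t}\psi_{i-t}\big)\Big)+\sum_{s<t\text{ in }\mathcal T}\omega(t-s),
\end{equation}
where $\omega(t)=\Av\big(d^i\mu(\min(\psi_i,d^{-t}\psi_{i-t}))\big)$.

\begin{proposition}\label{base}
Each subvariety $Z$ of codimension at least $2$ in $X$ which is contained in some $\Phi^{-k}(B)$ is negligible.
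\end{proposition}

\begin{proof}
By Noetherian induction, we may assume that $Z$ is irreducible and that its proper subvarieties are negligible. Put $\psi_i=\lambda_Z(x_i)$. Choose coprime forms $g,g'$ vanishing on $Z$, and apply Lemma~\ref{siegel} to $g\circ\Phi^t$ and $g'\circ\Phi^t$. Since $G(x_i)\ne0$ for a set of $i$ of density $1$, the first term on the right of \eqref{overlap} is $O(\sqrt J)$, uniformly in $\mathcal T$. So it suffices to find, for each $J$, sets $\mathcal T$ for which the last sum is arbitrarily small.

If $Z$ is not periodic, then $Z\cap\Phi^{-t}(Z)\subsetneq Z$, and so $\omega(t)=0$ for all $t\ge1$. Now let $Z$ have period $t_0$. Its cycle has a member in $B$, and multiplicities are multiplicative. By (B), the multiplicity $e_t$ of $Z$ in $\Phi^{-t}(Z)$ is therefore $o(d^t)$ as $t\to\infty$ through multiples of $t_0$. At the generic point of $Z$, the ideal of $\Phi^{-t}(Z)$ contains the $e_t$-th power of the ideal of $Z$. By Lemma~\ref{loj}, there is a subvariety $Z'\subsetneq Z$ with
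$$\min(\lambda_Z,\,d^{-t}\lambda_Z\circ\Phi^t)\le e_td^{-t}\lambda_Z+C_t\lambda_{Z'}.$$
Hence $\omega(t)=O(e_td^{-t})$, and we take for $\mathcal T$ widely spaced multiples of $t_0$.
\end{proof}

\subsection{Tangency conditions}\label{subsec:tan}
We consider two kinds of bundles $\cG\to X$.
\begin{itemize}
\item[(G)] $\cG=\Gr_q(TX)$, where $0<q<N$.
\item[(J)] $\cG$ is the bundle of lines in $TX\oplus\cO_X$. Its affine part is $TX$, on which we let $\Phi$ act by $\theta\mapsto d\Phi(\theta)+\zeta$, for a fixed $\zeta\in H^0(X,\Phi^*TX)$.
\end{itemize}
In both cases $\Phi$ acts on $\cG$ over $X\setminus R$, by linear isomorphisms between fibers. In case (J), an \emph{invariant vector field} is an element of $H^0(X,TX)$ whose graph is preserved by this action.

Let $y\in\cG(E)$ lie over $x$. Each valuation gives a norm on the fiber at $x$ of the underlying vector bundle, through a trivialization at the center. Let $\tau(y)$ be the logarithm of the norm of a Pl\"ucker vector of $y$. Since the linear maps defining the action are regular on $X$, we have
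\begin{equation}\label{tau}
\tau(\Phi(y))\preceq\tau(y)\qquad\text{if }x\notin R.
\end{equation}
For a fixed large integer $k_0$, we have $\tau(y)+k_0h(x)\sim h_{\cH}(y)$ with $\cH$ very ample on $\cG$.

Let $y_i\in\cG(E)$ lie over $x_i$ and satisfy $\Phi(y_{i+1})=y_i$. In case (J), we assume that the $y_i$ lie in the affine part, and that $y_0$ does not lie on an invariant vector field. A subset of a fiber of $\cG$ is called \emph{degenerate} if its members lie in a common hyperplane or, in case (G), contain a common line.

\begin{lemma}\label{closure}
There is an equidimensional subvariety $\cY\subset\cG$, containing every $y_i$, such that:
\begin{itemize}
\item[(a)] each component dominates $X$, and $\Phi^{-1}(\cY)=\cY$ over $X\setminus R$;
\item[(b)] $\{i\colon y_i\in Y\}$ has density $0$ whenever $\dim Y<\dim\cY$;
\item[(c)] if $x$ is a general point of $X$ or of a component of $\Phi^{-1}(B)$, then no component of the fiber $\cY_x$ is degenerate.
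\end{itemize}
\end{lemma}

\begin{proof}
We begin with the Noetherian argument behind Theorem~\ref{weak}. Take an irreducible subvariety of least dimension which contains $y_i$ with positive density. The closures of its forward images have the same dimension and at least the same density. Two distinct ones meet in a set visited with density $0$, so there are finitely many of them. Let $\cY$ be the cycle which they reach. It is forward invariant and contains infinitely many $y_i$, hence all of them. It satisfies (b), and its components dominate $X$ by admissibility.

For general $x$, the fibers $\cY_x$ and $\cY_{\Phi(x)}$ have the same pure dimension and the same number of components, so $\Phi$ maps the first onto the second. Over $X\setminus R$ the map on $\cG$ is \'etale, so all components of $\Phi^{-1}(\cY)$ dominate $X$. This proves (a).

Suppose that the geometric generic fiber has a degenerate component. In case (G), taking the sum or the intersection of the members of each such component gives an invariant web, contrary to (C). In case (J), no component lies at infinity. If the fiber has positive dimension, then the directions of the affine spans of the degenerate components give an invariant web. If it is finite with at least two points, then so do the differences of these points.

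There remains the case of a single point $\theta$, with coordinates in $K(X)^{1/p^a}$; take $a$ minimal. Then $\theta^{p^a}$ is a rational section of the Frobenius pullback $(TX)^{(p^a)}$. By invariance, its polar divisor $D$ satisfies $\Phi^*D\le D$, so $D=0$. If $a=0$, then $y_0$ lies on an invariant vector field, which we excluded. If $a>0$, differentiating the coordinates of $\theta^{p^a}$ gives a nonzero homomorphism $TX\to(TX)^{(p^a)}$ which commutes with $d\Phi$. By (C), its kernel is zero. The divisor $D'$ of its determinant satisfies $\Phi^*D'=D'+(p^a-1)R$. So $D'$ contains $B$, then $R_1$, and then every $\Phi^{-t}(R_1)$, which is absurd.

Thus (c) holds over a dense open subset of $X$. If $Y$ is a component of $\Phi^{-1}(B)$, then some $\Phi^{-t}(Y)$ meets this subset, and $\Phi^t$ is \'etale at its generic points. By (a), statement (c) holds for $Y$ as well.
\end{proof}

\begin{proposition}\label{bundle}
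Assume that $\mu(\tau(y_i))\le Cd^{-i}$. Let $Z\subset\cG$ be a closed subscheme lying over $\Phi^{-1}(B)$, whose fiber over a general point of each component is degenerate or empty. Then $\Av\big(d^i\mu(\lambda_Z(y_i))\big)=0$.
\end{proposition}

\begin{proof}
Replace $Z$ by $(Z\cap\cY)_{\rm red}$, put $n=\dim\cY$, and fix $J$. For $0\le t<J$, let $Z_t$ be the closure of the union of the components of $\Phi^{-t}(Z)$ which dominate components of $\Phi^{-t-1}(B)$. By Lemma~\ref{closure}, it has codimension at least $2$ in $\cY$. Since $\Phi^t$ is \'etale at the generic points of $\Phi^{-t-1}(B)$, Lemma~\ref{loj} gives
\begin{equation}\label{Zt}
\lambda_Z(y_{i-t})\le\lambda_{Z_t}(y_i)+C_t\lambda_{Y_t}(x_i),
\end{equation}
where $Y_t\subset\Phi^{-t-1}(B)$ has codimension at least $2$ in $X$.

Pull back the equations of $Z$ and of $\Phi^{-1}(B)$ under $\Phi^t$. We see that $Z_t$ is a union of components of the base locus $Z_t'\subsetneq\cY$ of a space of sections of $\cH^{a_t}$, where $a_t\le Cd^t$. Take a general linear projection $\pi\colon\cY\to\bP^n$. It is finite, and it maps no component of $Z_t$ into the image of a divisorial component of $Z_t'$. The norms of our sections are forms of degree $a_t\deg\cY$ with common zero set $\pi(Z_t')$. Divide them by their greatest common divisor and take two general linear combinations. We obtain coprime forms $g_t,g_t'$ of degree $O(d^t)$ which vanish on $\pi(Z_t)$.

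Now use \eqref{overlap} with $\psi_i=\lambda_Z(y_i)$ and $\mathcal T=\{0,\dots,J-1\}$. We have $\mu(h_{\cH}(y_i))=O(d^{-i})$. So the first term on the right is $O(\sqrt J)$, by \eqref{Zt}, Proposition~\ref{base}, and Lemmas~\ref{siegel} and~\ref{closure}(b). Each $\omega(t)$ vanishes, because $\Phi^{-1}(B)\cap\Phi^{-t-1}(B)$ is negligible. Letting $J\to\infty$ finishes the proof.
\end{proof}

\section{Proof of our main result}\label{sec:proof}

An \emph{$r$-jet} is a point $\xi\in X(E[T]/T^{r+1})$. Let $x$ be its base point. For each homogeneous coordinate $X_b$ with $X_b(x)\ne0$, write $(X_c/X_b)(\xi)=\sum_a\xi_{c,a}T^a$ and put
$$u_b(\xi)=\max\Big(0,\ \max_{c,\ 1\le a\le r}\tfrac1a\log|\xi_{c,a}|\Big).$$
At each valuation, let $u(\xi)=u_b(\xi)$ for an index $b$ with $|X_b(x)|$ maximal. This is the least $v(\beta)\ge0$ for which the substitution $T\mapsto\beta T$ makes $\xi$ integral, so the choice of $b$ is immaterial. Dividing power series shows that $u_b(\xi)\le u(\xi)+2\lambda_{X_b}(x)$ for every $b$. Therefore
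$$H(\xi):=u(\xi)+2h(x)=\max_b\big(u_b(\xi)+2\log|X_b(x)|\big)$$
is nef.

Let $\tPhi$ be an endomorphism of $\bP^N$ over $K[[T]]$ which reduces to $\Phi$. It acts on jets, and its action on $1$-jets is as in case (J). For $x\notin R$ we have
\begin{equation}\label{push}
u(\tPhi\xi)\le u(\xi)\le u(\tPhi\xi)+2\lambda_R(x).
\end{equation}
Indeed, $\tPhi$ stays integral under $T\mapsto\beta T$, which gives the first inequality. The second follows from Hensel's lemma, after multiplying $\beta$ by the square of the Jacobian.

Theorem~\ref{main} rests on the following geometric statement. We write $\xi^r$ for the $r$-jet of an arc $\xi$.

\begin{theorem}\label{jets}
Assume that $\tilde b\circ\tPhi=\tilde w^2\tilde c$, where $\tilde b,\tilde w,\tilde c$ are forms over $K[[T]]$ reducing to equations $b,w,c$ of $B,R_0,R_1$. Let $K'/K$ be algebraically closed, and let $\xi_j\in X(K'[[T]])$, for $j\ge0$, be arcs with $\tPhi\xi_{j+1}=\xi_j$ whose base points $x_j$ form an admissible sequence. Assume that $\tilde g(\xi_0)=0$ for some form $\tilde g$ over $K[[T]]$ whose reduction $g$ satisfies $dg(x_0)\neq0$. Then at least one of the following holds:
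\begin{itemize}
\item[(i)] $\xi_0^1$ lies on an invariant vector field;
\item[(ii)] there exist $r$ and a rational $\varepsilon>0$ such that $\varepsilon h(x_0)\preceq H(\xi_j^r)$ for infinitely many $j$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that both fail. Put $L=h(x_0)$, so that $h(x_j)\sim d^{-j}L$.

\smallskip
{\bf Step 1: the order of the jets.} Let $E^{(r)}$ be the algebraic closure of $K(\xi_0^r)$, and let $m_r$ be its transcendence degree. All $\xi_j^r$ are defined over $E^{(r)}$. By \eqref{push}, $H(\xi_j^r)\preceq H(\xi_0^r)+CL$, so these functions are bounded. Let $\kappa_r$ be the least $a$ such that
$$\lim_j L^a\,H(\xi_j^r)^{m_r-a}>0.$$
Clearly $\kappa_0\le m_0$.

The $r$-jets extending $\xi_j^{r-1}$ form an affine space over $E^{(r-1)}$ with direction $T_{x_j}X$, and $\tPhi$ induces affine isomorphisms between these spaces. Let $P_j$ be the locus of $\xi_j^r$ over $E^{(r-1)}$; its dimension is $k=m_r-m_{r-1}$. On valuations trivial on $E^{(r-1)}$, the function $u(\xi_j^r)$ is independent of $j$, and it is $1/r$ times the hyperplane at infinity of $P_0$. So the projection formula gives a constant $\gamma>0$ with
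\begin{equation}\label{proj}
\varphi_1\cdots\varphi_{m_{r-1}}\,H(\xi_j^r)^k=\gamma\,\varphi_1\cdots\varphi_{m_{r-1}}
\end{equation}
for all model functions $\varphi_l$ on $E^{(r-1)}$. As $H(\xi_j^{r-1})\le H(\xi_j^r)$, we get $\kappa_r\le\kappa_{r-1}$. If some $\kappa_r$ were $0$, then Proposition~\ref{int}(e) would give (ii). Hence we may fix $r\ge2$ with $\kappa_{r-1}=\kappa_r=:\kappa\ge1$.

Put $E=E^{(r-1)}$, $\nu=m_{r-1}-\kappa$, $u_j=u(\xi_j^{r-1})$ and $H_j=H(\xi_j^{r-1})$. Write $\langle\varphi_0\cdots\varphi_\nu\rangle=L^{\kappa-1}\varphi_0\cdots\varphi_\nu$. Then
\begin{equation}\label{null}
\lim_j\langle LH_j^\nu\rangle>0,\qquad\lim_j\langle H_j^{\nu+1}\rangle=0,\qquad\lim_jL^{\kappa-1}H(\xi_j^r)^{\nu+k+1}=0.
\end{equation}

\smallskip
{\bf Step 2: two functionals.} Let $\Pi_j$ be the affine span of $P_j$, let $W_j\subset T_{x_j}X$ be its direction, and let $q$ be their dimension. The coefficient of $T^r$ in $\tilde g(\xi_0)=0$ is a nontrivial affine equation for $P_0$, so $q<N$. Define
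$$U_j=U(\Pi_j)=\min_{\eta\in\Pi_j(E)}u(\eta).$$
Then $U_j\ge u_j$, and \eqref{push} holds for $U$ as well. In particular $U_j$ increases with $j$.

\begin{claim}\label{A}
There are bounded nef functions $A_j$ such that $A_j-H_j$ and $A_j-U_j$ are nef, $\tau(W_j)\preceq rA_j$, and $\lim_j\langle A_j^{\nu+1}\rangle=0$.
\end{claim}

\begin{proof}
In the chart $X_b\ne0$, the coefficients of $T^r$ identify $\Pi_j$ with an affine subspace of $E^N$, hence with a linear subspace of $E^{N+1}$. Let $Q_b$ be the logarithm of the sup norm of its Pl\"ucker vector. Let $Q_b'$ be the same for those coordinates which form the Pl\"ucker vector of $W_j$. By Cramer's rule,
$$\min_{\eta\in\Pi_j(E)}u_b(\eta)=\max\big(u_b(\xi_j^{r-1}),\ (Q_b-Q_b')/r\big).$$
As for $u$, the function $U_j$ is the maximum over $b$ of this expression minus $2\lambda_{X_b}(x_j)$. So $U_j+2h(x_j)+\frac1r\sum_bQ_b'$ is nef; let $A_j$ be its sum with $H_j$. We have $\tau(W_j)\preceq Q_b'\preceq rA_j$ and $A_j\preceq2H_j+\frac1r\sum_bQ_b$.

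If $\eta_0,\dots,\eta_q$ span $\Pi_j$, then
\begin{equation}\label{span}
Q_b\preceq r\big(H(\eta_0)+\dots+H(\eta_q)\big).
\end{equation}
Taking the preimages of fixed points spanning $\Pi_0$, we see from \eqref{push} that the $A_j$ are bounded. Next take independent generic points of $P_j$, and multiply \eqref{span} by $L^{\kappa-1}H_j^\nu\prod_lH(\eta_l)^k$. The projection formula gives
$$\langle Q_bH_j^\nu\rangle\le C\,L^{\kappa-1}H(\xi_j^r)^{\nu+k+1}.$$
By \eqref{null}, $\lim_j\langle A_jH_j^\nu\rangle=0$. Finally, for $M_j=H_j+\varepsilon L$ with $\varepsilon$ small, we have $\lim_j\langle M_j^{\nu+1}\rangle\ge\varepsilon/C$ and $\lim_j\langle A_jM_j^\nu\rangle\le C\varepsilon$. Proposition~\ref{int}(d) yields $\lim_j\langle A_j^{\nu+1}\rangle=O(\varepsilon)$, and we let $\varepsilon\to0$.
\end{proof}

Put $\mu_j(\varphi)=\langle\varphi H_j^\nu\rangle$ and $\mu'(\varphi)=\lim_j\langle\varphi A_j^\nu\rangle$. These functionals are positive, and $\lim_j\mu_j(\varphi)\le\mu'(\varphi)$ for $\varphi\succeq0$. By Claim~\ref{A},
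\begin{equation}\label{Usmall}
\lim_j\mu_j(U_j)=0.
\end{equation}
For $j\ge i$, \eqref{tau} gives $\tau(W_i)\preceq rA_j$ and $\tau(\xi_i^1)\preceq u(\xi_j^1)\preceq A_j$. Hence $\mu'(\tau(W_i))\le0$ and $\mu'(\tau(\xi_i^1))\le0$. So Proposition~\ref{bundle} applies to $\mu'$, both with $y_i=\xi_i^1$ and, if $q>0$, with $y_i=W_i$.

\smallskip
{\bf Step 3: the fold.} Choose an affine open set $X^\circ$ which meets $R_0$, lies in a standard chart, and is mapped into a standard chart. We dehomogenize in these charts. Since $R_0\to B$ is birational, we may assume that $c$ is invertible on $X^\circ$ and that $(w,s\circ\Phi)$ is \'etale there, where $s$ consists of $N-1$ affine coordinates. Let $\Sigma\subsetneq R_0$ be a subvariety which contains $R_0\setminus X^\circ$ and all points of $R_0$ lying in fibers with fewer than $d^N-1$ points. For a jet over $X^\circ$, let $w_a,c_a,s_a,z_a$ be the coefficients of $T^a$ in the values of $\tilde w$, $\tilde c$, $s\circ\tPhi$ and $\tilde b\circ\tPhi$.

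We use three subschemes to which Proposition~\ref{bundle} applies. In case (J), let $Z_0$ and $Z_1$ be defined by the equations $\tilde w\equiv0$ and $\tilde c\equiv0$ modulo $T^2$, homogenized along the fibers. In case (G), let $Z_2$ be defined by $x\in R_0$ and $\bigwedge^q(d\Phi|_W)=0$; it is empty if $q=0$. We claim that
\begin{align}
\min\big(\lambda_{R_0}(x),\lambda_R(x'),\lambda_R(x'')\big)&\le C\lambda_\Sigma(x),\label{three}\\
\lambda_{R_0}(x)&\le C\big(u(\xi)+\lambda_R(x')+\lambda_{Z_1}(\xi')\big),\label{tangent}\\
\min\big(\lambda_{R_0}(x),v(w_1)\big)&\le\lambda_{Z_0}(\xi)+C\lambda_\Sigma(x).\label{w1}
\end{align}
In \eqref{three}, $x,x',x''$ are distinct points of one fiber. In \eqref{tangent}, $\xi$ and $\xi'$ are $1$-jets at $x$ and $x'$ with the same image. In \eqref{w1}, $w_1$ is computed for a $1$-jet $\xi$ at $x$.

All three follow from Lemma~\ref{loj}. For \eqref{three}, three distinct points of a fiber cannot specialize to a point of local degree $2$. For \eqref{tangent}, suppose that $\xi$ is integral and centered on $R_0$, while $x'$ is centered off $R$. Then $\xi'$ is integral, and $\tilde b\circ\tPhi=\tilde w^2\tilde c$ vanishes modulo $T^2$ on the reductions of $\xi$ and $\xi'$. So $\xi'$ reduces into $Z_1$. Inequality \eqref{w1} is clear when $\lambda_\Sigma(x)=0$.

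By \eqref{push}, pulling back through the fold may create a pole of order up to $2\lambda_{R_0}$. The next claim says that this loss is absent near the valuations which matter to us.

\begin{claim}\label{fold}
There are constants $C_0,C_1,C_2$ with the following property. Let $x_i\in X^\circ$, and assume that the coefficient $w_1$ of $\xi_i$ is nonzero. At each valuation where
\begin{equation}\label{region}
\lambda_{R_0}(x_i)>C_0\big(U_i+\lambda_\Sigma(x_i)+\lambda_{Z_2}(W_i)\big),
\end{equation}
we have $u_i\le C_1\big(U_{i-1}+\lambda_\Sigma(x_i)\big)+C_2v(w_1)$.
\end{claim}

\begin{proof}
Write $\lambda=\lambda_\Sigma(x_i)$. We take $C_0$ large compared with the constants $C$ below. As $\min(\lambda_{R_0},\lambda_{X\setminus X^\circ})\le C\lambda_\Sigma$, condition \eqref{region} gives $\lambda_{X\setminus X^\circ}(x_i)\le C\lambda$. So fixed regular functions on $X^\circ$ and changes of chart contribute only $O(\lambda)$ to our estimates. Likewise, \eqref{region} shows that the inverse of $d\Phi|_{W_i}$ has logarithmic norm at most $\lambda_{Z_2}(W_i)$.

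Choose $\eta\in\Pi_i$ with $u(\eta)=U_i$, and compute $w_a,s_a,z_a$ for $\eta$. By \'etaleness, the coefficients of order $a$ of $\eta$ are fixed polynomials over $K[X^\circ]$ in $w_1,s_1,\dots,w_a,s_a$. Expanding $\tilde w^2\tilde c$, we get
\begin{equation}\label{expand}
z_2=c_0w_1^2+w_0F_2,\qquad z_{a+1}=2c_0w_1w_a+F_a'+w_0F_{a+1}\quad(2\le a<r).
\end{equation}
Here $F_a'$ is a polynomial over $K[X^\circ]$ in the $w_l,s_l$ with $l<a$, and the $F_a$ are such polynomials with $l\le r$. We have $\log|F_a|\le C(U_i+\lambda)$, so \eqref{region} gives $|w_0F_a|\le1$.

For $a<r$, the quantities $s_a$ and $z_a$ depend only on $\xi_{i-1}^{r-1}$, so their logarithmic sizes are at most $C(U_{i-1}+\lambda)$. The same is true of $z_r$. To see this, choose $\eta'\in\Pi_i$ with $u(\tPhi\eta')=U_{i-1}$. The bound holds for $z_r(\eta')$. The vector $\theta=\eta-\eta'$ lies in $W_i$, and $\log\|d\Phi(\theta)\|\le C(U_i+\lambda)$. Therefore
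$$\log\|\theta\|\le C\big(U_i+\lambda+\lambda_{Z_2}(W_i)\big).$$
Now $z_r(\eta)-z_r(\eta')=w_0\,(2c\,dw+w\,dc)(\theta)$, which has absolute value at most $1$ by \eqref{region}.

The first equation in \eqref{expand} gives $\log|w_1|\le C(U_{i-1}+\lambda)$. Since $p\ne2$, the others give, by induction on $a$,
$$\log|w_a|\le C\big(U_{i-1}+\lambda+v(w_1)^+\big)\qquad(1\le a<r).$$
Hence $u_i$ satisfies a bound of the same form. We conclude because $v(w_1)^+\le v(w_1)+C(U_{i-1}+\lambda)$.
\end{proof}

{\bf Step 4: a good level.} Choose $E_0$ to be a field of definition of $\xi_0^{r-1}$ and $\Pi_0$, and put $E_i=E_0(x_i)$. Then $\xi_i^{r-1}$ and $\Pi_i$ are defined over $E_i$, and $E_i/E_{i-1}$ is separable of degree at most $d^N$. If $M$ is very ample on a model of $E_0$, then $[E_i:E_0]\,h(x_i)M^{m_{r-1}-1}$ is a positive integer. So $[E_i:E_0]\ge d^i/C$. As $d\ge3$, the indices with $[E_i:E_{i-1}]\ge3$ have positive density.

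For $l\ge1$, the scheme $\Sigma_l=R\cap\Phi^{-l-1}(B)$ has codimension $2$, by (A). Fix $t\ge1$ and $\varepsilon>0$. By Propositions~\ref{base} and~\ref{bundle}, there are arbitrarily large $i$ with $[E_i:E_{i-1}]\ge3$ and
\begin{equation}\label{good}
\mu'\Big(\lambda_\Sigma(x_i)+\lambda_{Z_0}(\xi_i^1)+\lambda_{Z_1}(\xi_i^1)+\lambda_{Z_2}(W_i)+\sum_{l=1}^t\lambda_{\Sigma_l}(x_{i+l})\Big)\le\varepsilon d^{-i}.
\end{equation}
By Lemma~\ref{closure}, we may also require that $x_i\in X^\circ$ and $w_1\neq0$. Fix such an $i$. Choose $\sigma_1,\sigma_2\in\operatorname{Aut}(E/E_{i-1})$ for which $x_i,\sigma_1x_i,\sigma_2x_i$ are distinct, and put $\rho=\lambda_{R_0}(x_i)\sim\deg(R_0)d^{-i}L$.

\smallskip
{\bf Step 5: comparison.} Let $j>i+t$, and let $\delta\in(0,1)$ be rational. From now on, constants are independent of $i,j,t,\varepsilon,\delta$ unless a subscript indicates otherwise. For $\sigma\in\{\sigma_1,\sigma_2\}$, put
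\begin{align*}
\chi_\sigma&=\rho-C_0\big(U_i+\lambda_\Sigma(x_i)+\lambda_{Z_2}(W_i)+\lambda_R(\sigma x_i)\big),\\
G_\sigma&=C_1\big(U(\sigma\Pi_j)+\lambda_\Sigma(x_i)\big)+C_2v(w_1)+2\sum_{i<l\le j}\lambda_R(x_l),\\
\psi_\sigma&=\delta\chi_\sigma+u_j-G_\sigma,\qquad\varphi_\sigma=\min(\psi_\sigma^+,\,\delta\chi_\sigma^+).
\end{align*}
After increasing $C_0$, inequality \eqref{tangent} gives
\begin{equation}\label{chi}
\chi_\sigma^+\le C\lambda_{Z_1}(\sigma\xi_i^1).
\end{equation}
Since $\sigma$ fixes $\Pi_{i-1}$, inequality \eqref{push} gives
\begin{equation}\label{conjU}
U_{i-1}\le U(\sigma\Pi_j)\le U_{i-1}+2\sum_{i\le l\le j}\lambda_R(\sigma x_l).
\end{equation}
By Claim~\ref{fold}, \eqref{push} and \eqref{conjU}, we have $u_j\le G_\sigma$ wherever $\chi_\sigma>0$. Consequently $\psi_\sigma=\varphi_\sigma$ wherever $\varphi_\sigma>0$.

We first bound $\mu_j(\varphi_\sigma)$ from above. Let $A_j^\sigma$ be the conjugate of $A_j$. By Claim~\ref{A}, $\chi_\sigma$ is a difference of bounded nef functions, and $A_j^\sigma-U(\sigma\Pi_j)$ is nef. So $\psi_\sigma=\Lambda-\Lambda'$ with $\Lambda,\Lambda'$ bounded and nef, where $\Lambda-H_j$ is nef and
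$$\Lambda'=C_1A_j^\sigma+\delta D+D'.$$
Here $D$ is bounded and nef, and $D'$ is nef with $D'\preceq Cd^{-i}L$. As $0\le\varphi_\sigma\le\rho$, parts (b) and (c) of Proposition~\ref{int} give
$$\langle\varphi_\sigma\Lambda^\nu\rangle-\langle\varphi_\sigma\Lambda'^{\,\nu}\rangle=\sum_{a=0}^{\nu-1}\langle\varphi_\sigma^2\Lambda^a\Lambda'^{\,\nu-1-a}\rangle\le Cd^{-2i}.$$
Using $\varphi_\sigma\le\delta\chi_\sigma^+\le\delta\rho$, then \eqref{chi} and Galois invariance, we obtain
\begin{equation}\label{upper}
\mu_j(\varphi_\sigma)\le\langle\varphi_\sigma\Lambda^\nu\rangle\le C\Big(\delta\,\big\langle\lambda_{Z_1}(\xi_i^1)\,A_j^\nu\big\rangle+\delta^2d^{-i}+d^{-2i}\Big).
\end{equation}

For the lower bound, put
$$e=U_j+\lambda_\Sigma(x_i)+\lambda_{Z_0}(\xi_i^1)+\lambda_{Z_2}(W_i)+\sum_{\sigma\in\{1,\sigma_1,\sigma_2\}}\ \sum_{i<l\le j}\min\big(\rho,\lambda_R(\sigma x_l)\big).$$
At a given valuation, take $\sigma\in\{\sigma_1,\sigma_2\}$ with $\lambda_R(\sigma x_i)$ minimal. By \eqref{three}, \eqref{w1} and \eqref{conjU}, we have $\chi_\sigma^+\ge\rho-Ce$ and $\min(\rho,G_\sigma^+)\le Ce$. Since $u_j\ge0$, we also have $\varphi_\sigma\ge\delta\chi_\sigma^+-\min(\rho,G_\sigma^+)$. Hence
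\begin{equation}\label{lower}
\varphi_{\sigma_1}+\varphi_{\sigma_2}\ge\delta\rho-Ce.
\end{equation}

It remains to estimate $\mu_j(e)$. In the double sum, the terms with $l>i+t$ contribute $O(d^{-i-t})$. Since $\rho\le\lambda_B(x_{i-1})$, a term with $l\le i+t$ is at most $\lambda_{\Sigma_{l-i}}(\sigma x_l)$. This function is a difference of nef functions $\preceq C_td^{-i}L$. By \eqref{push}, $H_j-H_j^\sigma$ is $\sim$ a function whose absolute value is at most
$$2\sum_{i\le a\le j}\big(\lambda_R(x_a)+\lambda_R(\sigma x_a)\big)\preceq Cd^{-i}L.$$
Replacing $H_j$ by $H_j^\sigma$ one factor at a time, we find that
$$\mu_j\big(\lambda_{\Sigma_{l-i}}(\sigma x_l)\big)=\mu_j\big(\lambda_{\Sigma_{l-i}}(x_l)\big)+O_t(d^{-2i}).$$
So \eqref{Usmall} and \eqref{good} yield $\lim_j\mu_j(e)\le C(\varepsilon+d^{-t})d^{-i}+C_td^{-2i}$.

Apply $\lim_j\mu_j$ to \eqref{lower}, and use \eqref{null}, \eqref{good} and \eqref{upper}. We get
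$$\delta\le C\big(\delta^2+\varepsilon+d^{-t}\big)+C_td^{-i}.$$
This is false if we choose $\delta$ small, then $t$ large and $\varepsilon$ small, and finally $i$ large. Theorem~\ref{jets} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\alpha_n=\Phi^n(\alpha)$. Suppose that the orbit is dense and meets a hypersurface $V$ infinitely often. As $\Phi$ is finite, the orbit remains dense along each infinite progression. By Theorem~\ref{weak}, it visits each proper subvariety with Banach density $0$.

We may assume that $K$ is the algebraic closure of a finitely generated field of definition of $\Phi,\alpha,V$. Omitting one element of a transcendence basis makes this field a function field in one variable. The sum of the resulting heights has the Northcott property, so one of them is unbounded on the orbit. Thus our data are defined over a function field $F\subset K$ in one variable over an algebraically closed field $k$, and the Weil height satisfies $\hgt(\alpha_n)=\hat h\,d^n+O(1)$ with $\hat h>0$. A separating element of $F$ gives Hasse derivatives $D_l$. We distinguish two cases.

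\emph{Case I: $\Phi$ is conjugate over $K$ to a map defined over $k$.} Enlarging $F$, we assume that $\Phi$ is defined over $k$; then so are $b,w,c$. Let $q_n$ be the largest power of $p$ with $\alpha_n\in X(F^{q_n})$. Then $q_n\le q_{n+1}\le d^Nq_n$, and $q_{n+1}=q_n$ unless $\alpha_n\in R$. So $q_n=d^{o(n)}$.

\emph{Case II: otherwise.} We put $q_n=1$. Since $R_0$ is a reduced component of $R$, we may assume after a separable extension that $b,w,c$ are defined over $F$.

In both cases, define a $k$-algebra homomorphism
$$e_n\colon F^{q_n}\to F[[T]],\qquad e_n(a^{q_n})=\sum_l(D_la)^{q_n}T^l.$$
Applying it to coefficients gives $\tPhi,\tilde b,\tilde w,\tilde c$, which do not depend on $n$.

The set of visits to $V\cup R$ is infinite and has unbounded gaps. Choose an ultrafilter on the right endpoints $n$ of a sequence of gaps whose lengths tend to infinity. Let $K'$ be the corresponding ultrapower of $K$, and let $x_j$ and $\xi_j$ be the classes of $\alpha_{n-j}$ and $e_n(\alpha_{n-j})$. These make sense, because $q_{n-j}=q_n$ within the gap. The sequence $(x_j)$ is admissible, and $x_0\in V\cup R$.

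Let $F_\infty=\bigcap_nF^{q_n}$. Then $x_0$ lies on a hypersurface defined over $F_\infty$. Indeed, if $q_n$ is bounded, we take a power of an equation of $V\cup R$. Otherwise $F_\infty=k$, and we use that finitely many elements of $F$ which are linearly independent over $k$ remain so over $F^{q_n}$ for large $n$. The ultraproduct of the fields $F^{q_n}$ is separable over $F_\infty$. So there is a form $g$ over $F_\infty$ with $g(x_0)=0$ and $dg(x_0)\ne0$. Let $\tilde g=e_n(g)$ for large $n$. Theorem~\ref{jets} now applies.

Suppose that (ii) holds. We have $\hgt(D_la)\le C_l(\hgt(a)+1)$ for $a\in F$. So Proposition~\ref{int}(f) gives, for each $j$ as in (ii) and almost all $n$,
$$\varepsilon\hgt(\alpha_n)\le C\big(\hgt(\alpha_{n-j})+q_n\big),$$
with $C$ independent of $j$ and $n$. Then $\varepsilon\le Cd^{-j}$ for infinitely many $j$, which is absurd.

Hence (i) holds. The $1$-jet of $e_n(\alpha_n)$ lies on an invariant vector field $\theta$ for almost all $n$. In Case~I we have $\zeta=0$, so $\theta=0$ by (C). This contradicts the maximality of $q_n$.

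In Case~II, the $1$-jets of all later points of the orbit lie on $\theta$ too. Conjugate over $F$ so that $N+2$ of these points form the standard projective frame. Then $\theta$ becomes a global vector field which vanishes on this frame, so it is zero. Thus $\zeta=0$, and both $\Phi$ and a tail of the orbit are defined over $F^p$. We may therefore start again with $F^p$ in place of $F$. This cannot go on forever. Indeed, $\End_d^N$ has an affine geometric quotient under conjugation \cite{Lev}. Some coordinate of the image of $\Phi$ does not lie in $k$, and it cannot be a $p^a$-th power in the separable closure of $F$ for every $a$.
\end{proof}

\section{General endomorphisms}\label{sec:general}

Fix $p,N,d$ as in Theorem~\ref{general}. We call $\Phi$ \emph{generic} if it lies over the generic point of $\End_d^N$. A property holds for \emph{general} $\Phi$ if it holds on a dense open subset. A periodic subvariety is \emph{nontrivial} if it is neither a point nor $\bP^N$. We show that a general map has no invariant web and no nontrivial periodic subvariety. For related results in characteristic $0$, see \cite{Fak,GT}.

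\begin{lemma}\label{open}
\begin{itemize}
\item[(a)] For general $\Phi$, the critical scheme $R$ is an integral hypersurface.
\item[(b)] For general $\Phi$, the fiber over a general point of $\Phi(R)$ has $d^N-1$ points.
\item[(c)] There is a constant $C_3$ such that, for each $\ell$ and for general $\Phi$, all local degrees of $\Phi^\ell$ are at most $C_3$.
\end{itemize}
\end{lemma}

\begin{proof}
Part~(a) is a theorem of Olechnowicz and Weinreich \cite{OW}.

A fiber with one double point and no other multiple point persists under deformation of $\Phi$, as well as along the branch divisor. So for (b) it suffices to find one such fiber. Take $N$ products of $d$ linear forms. Let one factor of each, and a second factor of the last, vanish at a common point, and let the choices be otherwise general. Then add a form which vanishes at none of the common zeros.

The condition in (c) is open, so again one example suffices. As in \cite{DS}, we take the $N$-th symmetric power of a separable map of $\bP^1$ with no periodic critical point; the local degrees of all its iterates are bounded. For the map of $\bP^1$ we take $\beta\circ g$, where $g(z)=z^d+z$ and $\beta$ is a generic M\"obius transformation. To check it, specialize $\beta$ to a general matrix of rank $1$. Then each iterate sends each critical point to the image of this matrix, which is not critical.
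\end{proof}

\begin{lemma}\label{noweb}
A generic map has no invariant web.
\end{lemma}

\begin{proof}
We first find a point $x$ at which $N$ branches of $\Phi(R)$, each coming from a point of local degree $2$, meet transversally. We also want a noncritical preimage $x'$ of $x$ over which all iterates of $\Phi$ are \'etale. Such a configuration deforms, so it suffices to give one example. Let $g(z)=z^2g_1(z)+\gamma$, where $g_1\in\overline{\F}_p[z]$ is squarefree of degree $d-2$, $g_1(0)\ne0$, and $\gamma$ is transcendental. For $(g(z_1),\dots,g(z_N))$, take $x=(\gamma,\dots,\gamma)$ and $x'=(\beta,\dots,\beta)$ with $g_1(\beta)=0$. This works because the finite postcritical points of $g$ are nonconstant polynomials in $\gamma$.

Suppose that there is an invariant web of rank $N-k$. Multiplying the $k$-forms which define its sheets, and taking a power, we get a section $\Psi$ of $\operatorname{Sym}^n(\Omega^k_X)(a)$ with no divisorial zeros. It restricts nontrivially to a general linear $\bP^k$, so $a\ge n(k+1)$. By invariance, $\Phi^*\Psi$ is $\Psi$ times a power of the equation of $R$. Comparing degrees, the exponent is $a/(N+1)$.

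Take formal coordinates $z_1,\dots,z_N$ at $x$ which define the $N$ branches. Suppose that some monomial in the forms $dz_I$ has a coefficient in $\Psi$ which is nonzero at $x$. Substituting $z_l=w^2$ shows that $dz_l$ occurs in it at least $a/(N+1)$ times. Summing over $l$, we get $nk\ge Nn(k+1)/(N+1)$, which contradicts $k<N$.

So $\Psi$ vanishes at $x$, hence at $x'$ and on every $\Phi^{-t}(x')$. The latter is a reduced complete intersection of forms of degree $d^t$, so it lies on no hypersurface of smaller degree. Thus $\Psi=0$, a contradiction.
\end{proof}

\begin{lemma}\label{noper}
A generic map has no nontrivial periodic subvariety.
\end{lemma}

\begin{proof}
We use induction on $N$; the statement is empty for $N=1$. Suppose that there is such a subvariety, of dimension $m$. Its iterates and Galois conjugates support a cycle defined over the function field of $\End_d^N$. This gives a rational map from $\End_d^N$ to a Chow variety, and all components of its limit cycles are periodic.

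A given map $\Phi^t$ fixes only finitely many subvarieties of given dimension $m$ and given degree. Otherwise it would act on the total space of a one-parameter family of them, with degree equal both to $d^{tm}$ and to $d^{t(m+1)}$. By Zariski's main theorem, our rational map is therefore a morphism.

For $0\le a\le N$, let $H_a=\{X_a=0\}$, and let $o_a$ be the opposite vertex. Specialize to the map whose $a$-th coordinate is $X_a^d$, and whose other coordinates form a generic endomorphism $g$ of $H_a$. We claim that each component $Y$ of the cycle is $H_a$ or a line through $o_a$. If not, then the induction hypothesis, applied in $H_a$ and to the projection from $o_a$, shows that $Y$ is a hypersurface. Applied to $Y\cap H_a$, it gives $N=2$. Some branch of $Y$ at $H_a$ is then periodic. By Lemma~\ref{open}(c), whose proof also covers $N=1$, the map $g$ is unramified along the cycle of its center. So the order of $X_a$ on the branch, divided by the order of a local coordinate on $H_a$, is multiplied by $d$ at each step. This contradicts periodicity.

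For every $a$, this map specializes further to the $d$-th power map. Each component of the cycle of the power map is thus, for every $a$, either $H_a$ or a line through $o_a$. This is impossible if $N\ge3$. If $N=2$, all these components are coordinate lines; choose $a$ so that one of them is not $H_a$. We obtain a periodic point of the generic map $g$ of $\bP^1$ whose conjugates all specialize to $0$ or $\infty$ when $g$ specializes to $z^d$. As these two points are superattracting, it is a fixed point. But the fixed points of $g$ are all conjugate, and one of them specializes to $1$. This is a contradiction.
\end{proof}

\begin{proposition}\label{spread}
A general map has no invariant web and no nontrivial periodic subvariety.
\end{proposition}

\begin{proof}
First note that a map with these two properties satisfies (A)--(C), provided that it satisfies Lemma~\ref{open} for some $\ell$ with $d^\ell>C_3$. Indeed, $B=\Phi(R)$ is not periodic, which gives (A). A multiplicity $e$ as in (B) satisfies $e^\ell\le C_3^t$. In particular, Section~\ref{sec:back} applies to generic maps.

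If the proposition fails, there are maps $\Phi_n$ whose ultraproduct $\Phi$ is generic, and which all have an invariant web of rank $q$, or all have a periodic subvariety of dimension $q$, where $0<q<N$. Take a cycle of components of the web, or the cycle of the subvariety, and list it backwards as $Y_{n,0},Y_{n,1},\dots$. Start with a member of least degree with respect to $\cO_X(1)$, and let $m$ be its dimension. Then $Y_{n,i}\to Y_{n,0}$ has degree at least $d^{im}$.

Choose compatible generic points. They give $y_{n,i}\in\Gr_q(TX)$ over points $x_{n,i}$, where for a subvariety we take its tangent space. Define
$$\mu_n(\varphi)=\varphi\,h(x_{n,0})^{m-1}/h(x_{n,0})^m.$$

We claim that $\mu_n(\tau(y_{n,i}))\le Cd^{-i}$ for almost all $n$, with $C$ independent of $i$ and $n$. For webs, $d^i\mu_n(\tau(y_{n,i}))$ is periodic in $i$, while $\mu_n(\tau(y_{n,i}))$ is nondecreasing by \eqref{tau}. So the latter is at most $0$.

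For subvarieties, $d^i\mu_n(\tau(y_{n,i}))$ is at most the ratio $K_YM^{m-1}/M^m$, where $Y$ is the normalization of $Y_{n,i}$ and $M$ is the pullback of $\cO_X(1)$. Let $\beta_i$ be the maximum of this ratio and $1$. If $Y_{n,i}\to Y_{n,i-1}$ is separable, the ramification formula gives $\beta_{i-1}\le\max(1,\beta_i/d)$. Otherwise $Y_{n,i}$ lies in the critical divisor. The map is then a composite of boundedly many quotients $\pi\colon Y\to Y/\mathcal F$, followed by a separable map, where each time $\mathcal F$ is the kernel of the differential of the remaining map to $X$. By \cite{Eke},
$$\pi^*K_{Y/\mathcal F}=K_Y-(p-1)c_1(\mathcal F)=pK_Y+(p-1)c_1(T_Y/\mathcal F).$$
The sheaf $T_Y/\mathcal F$ embeds in the pullback of $TX$, and $TX$ embeds in a sum of copies of $\cO_X(2)$. So $\beta_{i-1}\le C\beta_i$. For each $\ell$ and almost all $n$, Lemma~\ref{open}(c) shows that at most $\log_2C_3$ of any $\ell$ consecutive steps are of this kind. Hence $\beta_{i-\ell}\le C\max(1,d^{-\ell}\beta_i)$, with $C$ independent of $\ell$. Taking $\ell$ large and using periodicity proves the claim.

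Let $x_i$ and $y_i$ be the ultraproducts of these points. Only finitely many $x_i$ lie in $R$, by Lemma~\ref{open}(c), and we discard an initial segment containing them. By Proposition~\ref{int}(f) and the claim, $\mu=\lim_n\mu_n$ is a positive functional on the algebraic closure of the field generated by the $y_i$. As $\mu(h(x_i))=d^{-i}$, the $x_i$ are nonconstant. The first paragraph of the proof of Lemma~\ref{closure}, applied in $X$, together with Lemma~\ref{noper}, shows that $(x_i)$ is admissible.

As in Step~4, for a set of $i$ of positive density there are conjugates $y_i',y_i''$ of $y_i$ over $y_{i-1}$ such that the three base points are distinct. We choose them for each $n$ separately, and recall that $\mu_n$ is Galois invariant. Let $\Sigma$ and $Z_2$ be as in Step~3. Let $Z_3\subset\Gr_q(TX)$ be defined by $c(x)=0$ and $dc|_W=0$. Then
$$\lambda_R(x_i)\le C\big(\lambda_\Sigma(x_i)+\lambda_{Z_2}(y_i)+\lambda_{Z_3}(y_i')+\lambda_{Z_3}(y_i'')\big).$$
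Indeed, suppose that $x_i$ is centered on $R\setminus\Sigma$ and $\lambda_{Z_2}(y_i)=0$. Then the reduction of $y_{i-1}$ is tangent to $B$. One of $y_i',y_i''$ is centered off $R$, so it reduces into $Z_3$. Thus Lemma~\ref{loj} applies.

Now apply $d^i\mu$ to this inequality. The left side gives $\deg R$. By Galois invariance and Propositions~\ref{base} and~\ref{bundle}, the right side is arbitrarily small for suitable $i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $\mathcal U$ be a dense open set on which Proposition~\ref{spread} holds, along with Lemma~\ref{open} for one $\ell$ with $d^\ell>C_3$. Each $\Phi\in\mathcal U(K)$ satisfies (A)--(C). If $\cO_\Phi(\alpha)$ is finite, then $S$ is eventually periodic. Otherwise the closure of the orbit has a periodic component of positive dimension, which must be $\bP^N$. Then Theorem~\ref{main} shows that $S$ is finite.
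\end{proof}

\begin{remark}
Our method does not reach every endomorphism of $\bP^N$. We need $p\ne2$ to solve \eqref{expand}, and $d\ge3$ to find three conjugates in Step~4, although Theorem~\ref{main} may be applied to an iterate of a quadratic map. The more serious restrictions are (A) and (C). The map of Example~\ref{additive} violates both, so a treatment of the remaining maps must account for sets of powers of $p$. Finally, the proof differentiates the points of the orbit, and so it says nothing about orbits over number fields.
\end{remark}

\end{document}
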